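# Toric degenerations of moduli of vector bundles and a polyhedral Verlinde formula in every rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n$ we give an explicit rational polyhedral cone whose lattice points count the $SL_n$ fusion coefficients at all levels. These lattice points form the semigroup of leading terms of the algebra of three-point conformal blocks. It follows that the Cox ring of the moduli stack of quasi-parabolic $SL_n$-bundles on a curve of any genus has a normal toric degeneration. Every $SL_n$ Verlinde number counts the lattice points of one explicit polytope, and positivity of fusion coefficients is decidable in polynomial time.

## 1. Introduction

### 1.1. Known results

Manon [M1] studied the coordinate rings of moduli of parabolic $SL_2$-bundles through their toric degenerations. He noted that for other groups his method gives degenerations that are not toric. In [M2] he proposed finding a polyhedral rule for the Verlinde formula, together with matching toric degenerations. He reduced this problem to the three-pointed line.

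To my knowledge, the best previous results are the following.

- Toric degenerations of the algebra of conformal blocks were known for $SL_2$ (Sturmfels–Xu [SX] in genus zero, Manon [M2] in general) and for $SL_3$ (Manon [M3]).
- A polytope for $SL_4$ fusion was proposed by Bégin, Kirillov, Mathieu and Walton [BKMW]. It was developed by Rasmussen and Walton [RW], who point out that a rigorous proof was lacking. Bégin, Cummins and Mathieu [BCM] asked for such a system of inequalities, a "fusion basis", in general.
- Finite generation of the algebra is known in type A (Belkale–Gibney [BG], Moon–Yoo [MY]) and in all classical types (Zhang–Zhou [ZZ]).
- In all ranks, fusion coefficients are quantum Littlewood–Richardson coefficients, so they are counted by the two-step puzzles of Buch, Kresch, Purbhoo and Tamvakis [BKPT]. Tableau rules exist in special cases; see Morse–Schilling [MoS]. The volumes of the moduli spaces were written as sums of volumes of many polytopes in [FT] and [FGLT].

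We solve Manon's problem for $SL_n$, for every $n$. The answer is a finite-level counterpart of the Berenstein–Zelevinsky and Knutson–Tao polytopes for tensor product multiplicities.

### 1.2. The cone

Fix $n\ge3$. We write $[i,j]=\{i,\dots,j\}$ and $[j]=[1,j]$. The symbol $\mathbf 1_A$ is the truth value of a statement $A$, and $\equiv$ means congruence modulo $2$.

Let $M$ be the lattice of pairs $z=(T,\epsilon)$. Here $\epsilon\in\mathbb Z^n$, and $T=(a_{r,c})$ is an integer array indexed by $1\le r\le n-1$ and $r\le c\le n$. All other $a_{r,c}$ are zero. Put
$$t_{r,c}=\sum_{s\le r}a_{s,c},\qquad \mu_r^{(c)}=\sum_{c'\le c}a_{r,c'}.$$
The *shape* of $T$ is $\mu_r=\mu_r^{(n)}$, and its *content* is $\alpha_c=t_{n-1,c}$.

We identify a semistandard tableau with the array in which $a_{r,c}$ counts the entries $c$ in row $r$. The tableaux are then the integer solutions of
$$a_{r,c}\ge0,\qquad \mu_r^{(c-1)}\ge\mu_{r+1}^{(c)}.\tag{P0}$$

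Put $\theta_1(T)=a_{1,2}$. For $2\le k\le n-1$ put
$$\theta_k(T)=\max_{1\le r<k}\Big(t_{r,k+1}-t_{r-1,k-1}+\max\big(0,\ \mu_{r+1}^{(k+1)}-\mu_r^{(k-1)}\big)\Big).$$
The second family of inequalities is
$$\epsilon_k\ge\theta_k(T)\qquad(1\le k\le n-1).\tag{P1}$$

A *node* is a pair $(r,j)$ with $1\le r<j\le n$. Its *layer* is $j$ and its *time* is $\tau=2r-j$, so $|\tau|\le j-2$ and $\tau\equiv j$. To each node attach the linear form
$$\pi(r,j)=\sigma_j+t_{r-1,j-1}-t_{r,j},\qquad \sigma_j=\epsilon_j-\epsilon_{j+1}+\cdots\pm\epsilon_n.$$

A *chain* is a nonempty sequence of nodes with strictly increasing times that starts and ends in layer $n$ and changes layer by $\pm1$ at each step. So a step from $(r,j)$ goes either down to $(r',j-1)$ with $r'\ge r$, or up to $(r',j+1)$ with $r'>r$. The third family of inequalities is
$$\pi(P_1)+\cdots+\pi(P_h)\ge0\qquad\text{for every chain }P_1,\dots,P_h.\tag{P2}$$

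Let $\mathcal P\subset M_{\mathbb R}$ be the rational polyhedral cone defined by (P0), (P1) and (P2).

### 1.3. Results

Let $\lambda,\mu,\nu$ be dominant weights of $SL_n$ of level at most $L$. The fusion coefficient $N_{\lambda\mu}^\nu(L)$ vanishes unless $\lambda+\mu-\nu$ lies in the root lattice, so we assume that it does. Represent the weights by integer vectors with $\mu_n=0$ and $|\lambda|+|\mu|=|\nu|$. Put $\hat\lambda_i=\lambda_i-\lambda_{i+1}$ for $i<n$ and $\hat\lambda_n=L-\lambda_1+\lambda_n$, and define $\hat\nu_i$ likewise.

Set $k^-=\max(k-1,1)$ and $k^+=\min(k+1,n)$. Consider the zigzag permutation
$$(w_1,\dots,w_n)=(\dots,5,3,1,2,4,6,\dots),\qquad w_{n+1}=w_1.$$
The $n$ pairs $\{w_i,w_{i+1}\}$ are exactly the $n$ pairs $\{k^-,k^+\}$. Define
$$\alpha_{w_i}=\nu_i-\lambda_i,\qquad
\epsilon_k=\begin{cases}\hat\lambda_i&\text{if }(w_i,w_{i+1})=(k^-,k^+),\\ \hat\nu_i&\text{if }(w_i,w_{i+1})=(k^+,k^-).\end{cases}\tag{1}$$

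**Theorem A.** *The fusion coefficient $N_{\lambda\mu}^\nu(L)$ is the number of semistandard tableaux $T$ of shape $\mu$ and content $\alpha$ such that $(T,\epsilon)$ satisfies (P1) and (P2).*

The level enters only through $\epsilon_n$, which has coefficient $1$ in every chain sum. So each tableau satisfying (P1) has an explicit threshold level, given by a shortest path problem.

For example, take $n=4$ and $\lambda=\mu=\nu=2\rho$. Then $\alpha=(3,3,3,3)$ and $\epsilon=(2,2,2,L-6)$. Twelve tableaux satisfy (P1). For $L=6,7,8,9$ the rule gives $1,7,11,12$, in agreement with the Kac–Walton formula. At $L=6$, the tableau with rows $111233/2234/44$ is excluded only by the chain $(1,4),(1,3),(1,2),(2,3),(3,4)$.

The substitution (1) is invertible over $\mathbb Z$. Hence every $z\in M$ has a level $L$ and three *boundary weights* $(\lambda^*,\mu^*,\nu)$, all depending linearly on $z$.

Let $\Gamma$ be a connected trivalent graph with first Betti number $g$ and $m$ labelled leaves, where $2g-2+m>0$. Order the three half-edges at each internal vertex. Let $\mathcal P_\Gamma$ be the cone of tuples $(z_v)$, with one $z_v\in\mathcal P$ for each internal vertex $v$, such that:

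- all $z_v$ have the same level $L$;
- all boundary weights are dominant of level at most $L$;
- the two weights on each internal edge are dual.

Let $S_\Gamma$ be the semigroup of lattice points of $\mathcal P_\Gamma$. Fixing $L$ and the leaf weights $\vec\lambda$ cuts out a rational polytope $\mathcal P_\Gamma(\vec\lambda,L)$.

**Theorem B.** *Let $(C,\vec p)$ be a smooth $m$-pointed complex projective curve of genus $g$.*

1. *The Cox ring of the moduli stack of quasi-parabolic $SL_n$-bundles on $(C,\vec p)$ degenerates flatly to the normal affine semigroup algebra $\mathbb C[S_\Gamma]$. The degeneration respects the grading by $(\vec\lambda,L)$.*
2. *The Verlinde number for $(g,\vec\lambda,L)$ is the number of lattice points of $\mathcal P_\Gamma(\vec\lambda,L)$.*
3. *The moduli space of semistable parabolic bundles with weights $\vec\lambda/L$ degenerates to the normal projective toric variety of this polytope. This includes $SU_C(n)$ for $g\ge2$.*

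As in [M1, M2], a flat degeneration may be a succession of flat specializations. Here the first takes place over $\overline{\mathcal M}_{g,m}$ and the others are Rees degenerations.

**Corollary C.** *Whether $N_{\lambda\mu}^\nu(L)>0$ can be decided in deterministic time polynomial in $n$ and $\log L$.*

The proof identifies $\mathcal P\cap M$ with a semigroup of leading terms. Sections 3 and 4 show that the inequalities are necessary. Section 5 uses the Cartier operator in characteristic $p$ to give a criterion for the semigroup to be saturated and polyhedral, with every facet at lattice distance one from a given point. Section 6 applies this criterion and determines the facets.

## 2. Conformal blocks as polynomials

Let $K$ be an algebraically closed field. Let $x=(x_{r,c})$ be a generic $n\times n$ matrix with columns $x_c$. For $I\subset[n]$, let $\Delta_I$ be the minor on the top $|I|$ rows and the columns $I$. For a tableau $T$, let $\Delta_T$ be the product of the $\Delta_I$ over the columns $I$ of $T$.

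By standard monomial theory, the $\Delta_T$ of shape $\mu$ form a basis of $V_\mu=H^0(Fl_n,\mathcal L_\mu)$. Those of content $\alpha$ form a basis of the weight space $V_\mu(\alpha)$.

Use the lexicographic order $x_{1,1}>\cdots>x_{1,n}>x_{2,1}>\cdots$, and write $\operatorname{in}f$ for the leading exponent of $f$. Then $\operatorname{in}\Delta_T=T$. Hence $\operatorname{in}f$ is a tableau for every nonzero $f\in V_\mu$. See [MS, Chapter 14].

For $k\in[n]$, let $d_k(f)$ be the degree in $u$ of $f$ after the substitution $x_{k^+}\mapsto x_{k^+}+ux_{k^-}$. Define
$$W_K(\mu,\alpha,\epsilon)=\{f\in V_\mu(\alpha): d_k(f)\le\epsilon_k\text{ for all }k\},$$
$$S_K=\{(\operatorname{in}f,\epsilon): 0\ne f\in W_K(\mu,\alpha,\epsilon)\text{ for some }\mu,\alpha\}\subset M.$$
The set $S_K$ is a monoid. The dimension of $W_K(\mu,\alpha,\epsilon)$ is the number of its elements with the given $\mu,\alpha,\epsilon$.

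**Lemma 2.1.** *Under (1), the space of level $L$ conformal blocks on $\mathbb P^1$ with weights $(\lambda^*,\mu^*,\nu)$ is isomorphic to $W_{\mathbb C}(\mu,\alpha,\epsilon)$. These isomorphisms are compatible with multiplication.*

*Proof.* The linear statement is Walton's formula, proved by Feingold and Fredenhagen [FF]. We recall the map in order to check that it is multiplicative.

Let $E_{c,c'}=\sum_r x_{r,c}\,\partial/\partial x_{r,c'}$. Use the positive system with simple root vectors $E_{w_i,w_{i+1}}$ for $i<n$, and let $\mathfrak n$ be the subalgebra they generate. Let $v_\nu\in V_\nu$ be a highest weight vector and $v_{-\lambda}\in V_\lambda^*$ a lowest weight vector.

The conformal blocks are the invariant forms $\Phi$ on $V_\lambda^*\otimes V_\mu^*\otimes V_\nu$ that vanish on $V_\lambda^*\otimes E_{w_1,w_n}^{\hat\nu_n+1}V_\mu^*\otimes v_\nu$; see [Bea, §4] and [FF, §6]. By the Parthasarathy–Ranga Rao–Varadarajan theorem, the map $\Phi\mapsto f=\Phi(v_{-\lambda},\cdot,v_\nu)$ identifies the space of all invariant forms with
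$$\{f\in V_\mu(\alpha):E_{w_i,w_{i+1}}^{\hat\lambda_i+1}f=0\text{ for }i<n\}.$$
We have $V_\lambda^*=U(\mathfrak n)v_{-\lambda}$, and $\mathfrak n$ kills $v_\nu$ and commutes with $E_{w_1,w_n}$. So the extra vanishing condition is $E_{w_1,w_n}^{\hat\nu_n+1}f=0$.

By $\mathfrak{sl}_2$-theory, $E_{w_i,w_{i+1}}^{\hat\lambda_i+1}f=0$ is equivalent to $E_{w_{i+1},w_i}^{\hat\nu_i+1}f=0$. The $n$ conditions therefore say that $d_k(f)\le\epsilon_k$ for all $k$.

Multiplication of conformal blocks is dual to the Cartan inclusions $V_{\lambda+\lambda'}\to V_\lambda\otimes V_{\lambda'}$ [M2, §2]. These send compatibly normalized extremal vectors to tensor products of extremal vectors. So $\Phi\mapsto f$ is multiplicative. ∎

All our results follow from the next theorem.

**Theorem 2.2.** $S_{\mathbb C}=\mathcal P\cap M$.

## 3. One condition at a time

**Lemma 3.1 (exchange).** *Let $2\le k\le n-1$. Suppose that $k-1\in I\setminus J$, that $k+1\in J\setminus I$, and that $|I\cap[k-1]|\le|J\cap[k-1]|$. Then there is a weight vector $f$ with $\operatorname{in}f=\operatorname{in}(\Delta_I\Delta_J)$ and $d_k(f)=0$.*

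*Proof.* Let $\bar g$ be obtained from $g=\Delta_I\Delta_J$ by swapping $x_{k-1}$ and $x_{k+1}$. Then $f=g-\bar g$ is bilinear and alternating in these two columns, so $d_k(f)=0$.

The leading monomials of $g$ and $\bar g$ agree above row $|I\cap[k-1]|$. In that row, an entry $k-1$ of $g$ is replaced by a larger entry in $\bar g$. So $\operatorname{in}f=\operatorname{in}g$. ∎

**Proposition 3.2.** *Let $1\le k\le n-1$.*

1. *Over any $K$, for every tableau $T$ there is a weight vector $f$ with $\operatorname{in}f=T$ and $d_k(f)\le\theta_k(T)$.*
2. *Over $\mathbb C$, every nonzero weight vector $f$ has $d_k(f)\ge\theta_k(\operatorname{in}f)$.*

*Proof.* (1) For $k=1$ take $f=\Delta_T$. Now let $k\ge2$.

Read the columns of $T$ from left to right. Mark a column "(" if it contains $k+1$ but not $k-1$, and ")" if it contains $k-1$ but not $k+1$. Match the parentheses.

The entries at most $k-1$ form a Young diagram, so Lemma 3.1 applies to each matched pair. Multiply the resulting elements together with the minors of the remaining columns. The product $f$ has $\operatorname{in}f=T$, and $d_k(f)$ is the number of unmatched "(".

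If there are none we are done, since $\theta_k(T)\ge0$. Otherwise let the leftmost unmatched "(" have its entry $k+1$ in row $r$. Then $r\le k$. The number $d_k(f)$ is the excess of entries $k+1$ over entries $k-1$ in this column and those to its right.

Extending this range leftwards to column $\mu_r^{(k)}+1$ adds only columns containing $k+1$, so it does not decrease the excess. Put $\beta_r=t_{r,k+1}-t_{r-1,k-1}$. Counting row by row gives
$$d_k(f)\le\beta_r+\max\big(0,\mu_r^{(k)}-\mu_{r-1}^{(k-2)}\big),$$
where the last term is omitted if $r=1$.

Suppose that $r\ge2$ and $\mu_r^{(k)}\ge\mu_{r-1}^{(k-2)}$, which always holds when $r=k$. Then the right side equals $\beta_{r-1}+\mu_r^{(k+1)}-\mu_{r-1}^{(k-1)}$. In all other cases it equals $\beta_r$ with $r<k$. Either way it is at most $\theta_k(T)$.

(2) Apply the Parthasarathy–Ranga Rao–Varadarajan theorem and the Littlewood–Richardson rule, with all Dynkin labels of $\lambda$ but one taken large. This gives the standard formula
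$$\dim\{f\in V_\mu(\alpha):E_{i,i+1}^{e+1}f=0\}=\#\Big\{T:\max_{1\le r\le i}(t_{r,i+1}-t_{r-1,i})\le e\Big\},\tag{2}$$
where $T$ ranges over the tableaux of shape $\mu$ and content $\alpha$.

For $k\ge2$, let $T\mapsto\tilde T$ be the Bender–Knuth involution exchanging $k$ and $k+1$. It fixes the vertical dominoes $(k,k+1)$, and in each row it swaps the numbers of the remaining entries $k$ and $k+1$. Therefore
$$\tilde t_{r,k}=t_{r,k+1}+\max\big(0,\mu_{r+1}^{(k+1)}-\mu_r^{(k-1)}\big),$$
and so $\theta_k(T)=\max_{r<k}(\tilde t_{r,k}-\tilde t_{r-1,k-1})$.

Swapping $x_k$ and $x_{k+1}$ conjugates $E_{k-1,k+1}$ to $E_{k-1,k}$. So (2) gives
$$\dim\{f\in V_\mu(\alpha):d_k(f)\le e\}=\#\{T:\theta_k(T)\le e\}.$$
For $k=1$ this is (2) itself. By (1), every tableau counted on the right is a leading exponent of the space on the left. Hence that space has no other leading exponents. ∎

## 4. The chain inequalities are necessary

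In this section $K=\mathbb C$. We remove the rows of the matrix one at a time and follow certain orders of vanishing.

Let $f\ne0$ be any polynomial in a matrix with $n$ columns that is homogeneous in each row and in each column. Let $\alpha_c$ be its column degrees.

For $B\subset[i+1,n]$, substitute $x_i=\zeta+\sum_{c\in B}\kappa_cx_c$, where the $\kappa_c$ are indeterminates. Let $\operatorname{ord}_{i,B}(f)$ be the order of the result in $\zeta$. By homogeneity, it equals $\alpha_i$ minus the degree of the result in $\kappa$. It is also the least multiplicity of $f$ on the irreducible variety where the columns indexed by $\{i\}\cup B$ are linearly dependent. Put
$$\gamma_k(f)=\operatorname{ord}_{k^-,\{k^+\}}(f)=\alpha_{k^+}-d_k(f),\qquad o_j(f)=\operatorname{ord}_{j,[j+1,n]}(f).$$
In particular $o_{n-1}=\gamma_n$ and $o_n=\alpha_n$.

Let $y_c$ be the column $x_c$ without its first entry. Let $\prod_c x_{1,c}^{a_c}$ be the largest first-row monomial occurring in $f$, and let $f'(y)$ be its coefficient. The column degrees of $f'$ are $\alpha'_c=\alpha_c-a_c$. Let $f^{[i]}$ be the coefficient of $\prod_{c\le i}x_{1,c}^{a_c}$ in $f$.

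**Lemma 4.1.** *Both $f^{[i]}$ and $f'$ vanish to order at least $\operatorname{ord}_{i,B}(f)-a_i$ along each subspace $y_i=\sum_{c\in B}\kappa_cy_c$.*

*Proof.* Substitute $x_i\mapsto x_i+\sum\kappa_cx_c$ in $f$ and take the coefficient of $\prod_{c\le i}x_{1,c}^{a_c}$. Since $a_i$ is maximal, the result is $f^{[i]}$ with the substitution $y_i\mapsto y_i+\sum\kappa_cy_c$. Its degree in $\kappa$ is therefore at most $\alpha_i-\operatorname{ord}_{i,B}(f)$.

The polynomial $f^{[i]}$ is homogeneous of degree $\alpha_i-a_i$ in $y_i$, so the claim follows for $f^{[i]}$. It passes to $f'$, which is a coefficient of $f^{[i]}$. ∎

**Lemma 4.2.** *Let $g$ be a polynomial in vectors $\eta,\xi_1,\dots,\xi_{h'}$ of equal length, and possibly in other variables. Let $h\le h'$, and put $Z_\kappa=\{\eta=\sum_s\kappa_s\xi_s\}$. Suppose that:*

- *$g$ has order at least $b_s$ in $\xi_s$ for each $s\le h$;*
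- *$g$ has total degree at most $D$ in $\xi_1,\dots,\xi_h$;*
- *$g$ has order at least $o$ along $Z_\kappa$ whenever $(\kappa_1,\dots,\kappa_h)=(1,-1,1,\dots)$.*

*Then $g$ has order at least $o+\sum b_s-D$ along every $Z_\kappa$.*

*Proof.* Order along $Z_\kappa$ is tested by derivatives in $\eta$. Each such derivative lowers $o$ by at most one and preserves the other hypotheses. So it suffices to show that $g$ vanishes on every $Z_\kappa$ when $o>D-\sum b_s$.

Take a point $(\eta,\xi)$ on one of the special subspaces. Consider the polynomial in $u_1,\dots,u_h$ given by
$$g(\eta,u_1\xi_1,\dots,u_h\xi_h,\xi_{h+1},\dots,\xi_{h'})\Big/\prod_s u_s^{b_s}.$$
It has degree less than $o$, and it has multiplicity at least $o$ at $u=(1,\dots,1)$. So it is zero. Thus $g$ vanishes on $Z_\kappa$ whenever $\kappa_1\cdots\kappa_h\ne0$, and hence on every $Z_\kappa$. ∎

**Lemma 4.3.** *Let $1\le i\le j\le n-1$, and put*
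$$R=o_j(f)+\sum_{k=i+1}^{j}\big(\gamma_k(f)-\alpha'_{k+1}\big).$$
*Then $o_{i+1}(f')\ge R$ and $o_i(f')\ge R-a_i$.*

*Proof.* Let $F(y)$ be $f$ with its first row set equal to $(1,\dots,1)$. It is homogeneous, and $f'$ is its component of lexicographically smallest multidegree in $y_1,\dots,y_n$. Use the coordinates
$$y_1,\dots,y_i,\qquad \eta=y_{i+1}-y_i,\qquad \xi_c=y_c-y_{c-2}\quad(c\ge i+2).$$

For $i<k\le j$, the polynomial $F$ has order at least $\gamma_k(f)$ in $\xi_{k+1}$. It also has order at least $o_j(f)$ along each subspace
$$\eta=(\xi_{i+2}-\xi_{i+3}+\cdots\pm\xi_{j+1})+\sum_{c\ge j+2}\kappa_c\xi_c.$$
Indeed, this equation reads $\pm(y_{j+1}-y_j)=\sum_{c\ge j+2}\kappa_c\xi_c$, which is an affine dependence among $y_j,\dots,y_n$.

These vanishing properties are invariant under scaling any of the new coordinates $y_1,\dots,y_i,\xi_{j+2},\dots,\xi_n$. So they pass to homogeneous components in those coordinates.

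*First inequality.* The change of coordinates is unitriangular. Hence the lexicographically smallest component of $F$ in the new coordinates is $f'(y_1,\dots,y_i,\eta,\xi)$.

Let $g$ be the component of $F$ that has degree $\alpha'_c$ in $y_c$ for $c\le i$, and degree $\alpha'_c$ in $\xi_c$ for $c\ge j+2$. Every monomial of $g$ has degree at least $\alpha'_{i+1}$ in $\eta$. By homogeneity, $g$ has degree at most $D=\alpha'_{i+2}+\cdots+\alpha'_{j+1}$ in $\xi_{i+2},\dots,\xi_{j+1}$.

By Lemma 4.2, $g$ has order at least $R$ along every subspace $\eta=\sum\kappa_c\xi_c$. This property passes to all multihomogeneous components of $g$. So $o_{i+1}(f')\ge R$.

*Second inequality.* For $i=j$ this is Lemma 4.1, so let $i<j$. Replace $F$ by the dehomogenization $F_0$ of $f^{[i]}$. It inherits the vanishing properties above that involve only columns to the right of column $i$. By Lemma 4.1, it has order at least $\gamma_{i+1}(f)-a_i$ in $\xi_{i+2}$.

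In the new coordinates, every monomial of $F_0$ has total degree at least $\alpha'_i+\alpha'_{i+1}$ in $(y_i,\eta)$. Let $g$ be the component of $F_0$ of degree $\alpha'_c$ in $\xi_c$ for $c\ge j+2$. Again $g$ has degree at most $D$ in $\xi_{i+2},\dots,\xi_{j+1}$. By Lemma 4.2, it has order at least $R-a_i$ along every subspace $\eta=\sum\kappa_c\xi_c$.

The same holds for its component of degree $\alpha'_c$ in every $\xi_c$, which is $f'(y_1,\dots,y_i,y_i+\eta,\xi)$. Thus $f'(y)$ has order at least $R-a_i$ along every subspace $y_i=y_{i+1}-\sum_{c\ge i+2}\kappa_cy_c$. Homogeneity in $y_{i+1}$ now gives $o_i(f')\ge R-a_i$. ∎

**Proposition 4.4.** $S_{\mathbb C}\subset\mathcal P$.

*Proof.* Let $0\ne f\in W_{\mathbb C}(\mu,\alpha,\epsilon)$ and $T=\operatorname{in}f$. We know (P0), and Proposition 3.2 gives (P1).

Put $f_1=f$, $f_{r+1}=f_r'$ and $o\langle r,j\rangle=o_j(f_r)$. The column degrees of $f_r$ are $\alpha_c-t_{r-1,c}$. For $2\le k\le n-1$, repeated use of Lemma 4.1 gives
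$$\gamma_k(f_r)\ge\alpha_{k+1}-\epsilon_k-t_{r-1,k-1}.$$

Consider paths through the symbols $\langle r,j\rangle$ made of the following moves.

| Type | Move | Cost |
|---|---|---|
| I | $\langle r,j\rangle\to\langle r,j-1\rangle$ | $\epsilon_j+t_{r-1,j-1}-t_{r,j+1}$ |
| II | $\langle r,j\rangle\to\langle r+1,j\rangle$ | $a_{r,j}$ |
| III | $\langle r,j\rangle\to\langle r+1,j+1\rangle$ | $0$ |

Take a run of moves of type I, possibly empty, followed by one move of type II or III. Lemma 4.3 says that along it $o$ drops by at most the total cost.

Given a chain $(r_1,j_1),\dots,(r_h,j_h)$, we build a path through the symbols $\langle r_s,j_s-1\rangle$.

- Go from $\langle1,n-1\rangle$ to $\langle r_1,n-1\rangle$ by moves II. The cost is $t_{r_1-1,n-1}$.
- For a down step $(r,j)\to(r',j')$, use one move I and then moves II. The cost is $\epsilon_{j'}+t_{r'-1,j'-1}-t_{r,j}$.
- For an up step $(r,j)\to(r',j')$, use one move III and then moves II. The cost is $t_{r'-1,j'-1}-t_{r,j}$.
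- Finish with a move III to $\langle r_h+1,n\rangle$.

At the start $o\ge\alpha_n-\epsilon_n$, and at the end $o=\alpha_n-t_{r_h,n}$. Therefore
$$\epsilon_n+\sum_{\text{down steps}}\epsilon_{j'}+\sum_{s=1}^h(t_{r_s-1,j_s-1}-t_{r_s,j_s})\ge0.$$
The chain has as many steps from layer $k+1$ to layer $k$ as from $k$ to $k+1$, and $\sigma_k+\sigma_{k+1}=\epsilon_k$. So the terms in $\epsilon$ add up to $\sum_s\sigma_{j_s}$. This is (P2). ∎

## 5. A Frobenius criterion for polyhedrality

The next lemma is modelled on the description of Gorenstein cones by Danilov, Stanley and Hibi. Here finite generation is a conclusion rather than a hypothesis.

**Lemma 5.1.** *Let $S$ be a submonoid of a lattice $M$ that generates $M$ as a group. Let $\mathcal C\ne M_{\mathbb R}$ be the closed convex cone that it spans. Let $\delta\in M\cap\operatorname{int}\mathcal C$, and let $p\ge2$ be an integer. Suppose that for all $z\in M$,*
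$$p(z+\delta)-\delta\in S\ \Longrightarrow\ z\in S.\tag{3}$$
*Then there is a finite set $\mathcal F$ of integral linear forms, each with $\ell(\delta)=1$, such that*
$$S=\{z\in M:\ell(z)\ge0\text{ for all }\ell\in\mathcal F\}.$$

*Proof.* Let $y\in M\cap\operatorname{int}\mathcal C$. Choose a finitely generated submonoid of $S$ that generates $M$ and has $y$ in the interior of its cone. Such a monoid contains all lattice points of some translate of its cone. So $p^ey-\delta\in S$ for large $e$, and applying (3) $e$ times gives $y-\delta\in S$. Thus
$$M\cap\operatorname{int}\mathcal C\subset\delta+S.\tag{4}$$
Since $\delta+\mathcal C\subset\operatorname{int}\mathcal C$, it follows that $S=\mathcal C\cap M$.

Define $\psi(y)=\max\{t:y-t\delta\in\mathcal C\}$. This function is finite, concave and positively homogeneous, hence Lipschitz. It satisfies $\psi(y+t\delta)=\psi(y)+t$, and $\mathcal C=\{\psi\ge0\}$. By (4), $\psi$ takes no value in $(0,1)$ on $M$. Hence $\psi(M)\subset\mathbb Z$.

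Let $v$ be a point where $\psi$ is differentiable. Choose $y_N\in M$ at bounded distance from $Nv$. For each $u\in M$, the integers $\psi(y_N+u)-\psi(y_N)$ converge to $d\psi_v(u)$ as $N\to\infty$. So $d\psi_v$ is integral.

The differentials $d\psi_v$ are bounded, so they form a finite set $\mathcal F$. Each of them takes the value $1$ on $\delta$ and satisfies $d\psi_v\ge\psi$, with equality at $v$. The points of differentiability are dense, so $\psi=\min_{\ell\in\mathcal F}\ell$. ∎

We return to our lattice $M$. Let $\delta=(T_\delta,(2,\dots,2))$, where $T_\delta$ has shape $2\rho=(2n-2,\dots,2,0)$ and $a_{r,c}=1$ for all $r<c$.

**Lemma 5.2.** *If $K$ has characteristic $p>0$, then $S_K$ satisfies (3).*

*Proof.* The canonical bundle of $Fl_n$ is $\omega=\mathcal L_{-2\rho}$. Twisting the Cartier operator $F_*\omega\to\omega$ by $\mathcal L_{\mu+2\rho}$ gives a map
$$\operatorname{Tr}:V_{p(\mu+2\rho)-2\rho}\to V_\mu;$$
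see [BK, §1.3].

Restrict to the big cell of upper unitriangular matrices, with coordinates $u=(x_{r,c})_{r<c}$. There, up to a nonzero constant,
$$\operatorname{Tr}\Big(\sum_b \kappa_bu^b\Big)=\sum_b \kappa_b^{1/p}\,u^{(b+1)/p-1}.\tag{5}$$
The exponents are computed coordinatewise, and terms with nonintegral exponents are omitted. The same formula holds in any coordinates on the cell that have the same volume form.

Restriction to the cell keeps the upper triangular monomials of a given shape distinct. The order that it induces on their off-diagonal exponents is translation invariant and does not depend on the shape.

Let $z=(T,\epsilon)$, and let $f$ witness that $p(z+\delta)-\delta\in S_K$. The off-diagonal exponents of its leading term are $p(a_{r,c}+1)-1$. By (5), $\operatorname{Tr}f$ is a nonzero weight vector with leading exponent $T$.

Now fix $k$ and put $v=x_{k^-,k^+}$. For $r<k^-$, replace the coordinate $x_{r,k^+}$ by $x_{r,k^+}-vx_{r,k^-}$. This change of coordinates has Jacobian $1$. In the new coordinates, the substitution defining $d_k$ only translates $v$, so $d_k=\deg_v$.

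We have $\deg_vf\le p(\epsilon_k+2)-2$. So (5) gives $\deg_v\operatorname{Tr}f<\epsilon_k+1$. Hence $z\in S_K$. ∎

## 6. The inequalities are sufficient

In this section $K$ has characteristic $p>0$ and $S=S_K$. We prove that $\mathcal P\cap M\subset S$.

We regard $\pi$ as a linear map from $M$ to the integer arrays indexed by nodes. For such an array $U$, let $U^{\le k}$ and $U^{>k}$ be its parts in the layers $j\le k$ and $j>k$.

### 6.1. Some elements of $S$

Let $e_k\in S$ be the element with $T=0$ whose $\epsilon$ is the $k$-th unit vector. View a set $I\subsetneq[n]$ as a one-column tableau, and put $\chi_c=\mathbf 1_{c\in I}$. The minor $\Delta_I$ gives the element
$$z(I)=(I,0)+\sum_k\chi_{k^+}(1-\chi_{k^-})\,e_k\ \in S.$$
The $e_k$, together with the $z(I)$ for intervals $I$, generate the group $M$. Directly from the definitions,
$$\pi(e_k)(r,j)=(-1)^{k-j}\mathbf 1_{j\le k},\qquad \pi(I,0)(r,j)=(\chi_{j-1}-\chi_j)\,\mathbf 1_{r>|I\cap[j-1]|}.\tag{6}$$

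**Frozen elements.** Call the following $2n-1$ elements *frozen*:
$$e_1,\qquad z([r])=([r],0)\quad(1\le r<n),\qquad z([i,n])=([i,n],0)+e_{i-1}+e_i\quad(2\le i\le n).$$
They are linearly independent, and by (6) they lie in $\ker\pi$. Moreover,
$$\delta=e_n+(\text{the sum of the frozen elements}).\tag{7}$$

**Lemma 6.1.** *For each node $(r,j)$ there is an element of $S$ whose image under $\pi$ is the unit array at $(r,j)$.*

*Proof.* Put $i=j-r$. Form the shuffle sum
$$G=\sum_{B\subset[i+1,n],\ |B|=r-1}\pm\,\Delta_B\,\Delta_{([r],\,[i+1,n]\setminus B)}.$$
The second minor uses the concatenated list of columns, and it is zero if a column repeats.

The sum is multilinear and alternating in the list $x_1,\dots,x_r$, and separately in the list $x_{i+1},\dots,x_n$. Hence $d_k(G)\le d_k(\Delta_{[r]}\Delta_{[i+1,n]})$ for all $k$.

In every nonzero term, the second minor contains the columns $[r]$. So the leading monomial comes only from $B=[i+1,j-1]$. Thus
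$$([i+1,j-1],0)+([r]\cup[j,n],0)+e_i+e_{i+1}\in S.$$
When $i=1$ we discard the factor $\det x$ and the column $[n]$. This affects neither $d_k$ nor the calculation below.

By (6), the image of this element has the following value at a node $(s,l)$:
$$\big(-\mathbf 1_{l=i+1}+\mathbf 1_{l=j,\ s\ge r}\big)-\mathbf 1_{l=j,\ s>r}+\mathbf 1_{l=i+1}=\mathbf 1_{(s,l)=(r,j)}.\qquad ∎$$

The rank of $M$ is $\binom n2+2n-1$, and there are $\binom n2$ nodes. So the frozen elements span $\ker\pi$ over $\mathbb R$.

**Alternating columns.** For $2-n\le b\le n-1$, put
$$I_b=\{\max(r,2r-b):r\ge1\}\cap[n].$$
This set is $\{1,\dots,b,b+2,b+4,\dots\}$ if $b\ge1$, and $\{2-b,4-b,\dots\}$ if $b\le0$. We have
$$z(I_b)=(I_b,0)+\mathbf 1_{b\le0}\,e_{1-b}+\mathbf 1_{b\equiv n}\,e_n.$$
Each entry $c>r$ occurs in row $r$ of exactly one $I_b$. Each of the lengths $1,\dots,n-1$ occurs twice. This gives a second decomposition of $\delta$:
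$$\delta=\sum_b z(I_b)+e_1+\cdots+e_{n-1}-(n-3)e_n.\tag{8}$$

Let $U_b$ be the array with value $(-1)^{b+j+1}\mathbf 1_{\tau\ge b}$ at a node of layer $j$ and time $\tau$. In the alternating part of $I_b$, the entry $c$ lies in row $(c+b)/2$. So (6) gives
$$\pi(z(I_b))=U_b+\mathbf 1_{b\equiv n}\,\pi(e_n).\tag{9}$$
Similarly, for $|b|+2\le k\le n-1$,
$$\pi\big(z(I_b\cap[k])\big)=U_b^{\le k}\qquad\text{if }k\not\equiv b,\tag{10}$$
$$\pi\big(z(I_b\cup[k+1,n])\big)=U_b^{\le k}+\pi(e_k)\qquad\text{if }k\equiv b.\tag{11}$$

### 6.2. The point $\delta$ is interior

Let $\ell$ be a real linear form that is nonnegative on $S$ and vanishes on the frozen elements. Then $\ell=\sum_P\ell_P\,\pi(P)$, summed over the nodes. By Lemma 6.1, all $\ell_P\ge0$, and they are integers if $\ell$ is integral. Put
$$s_b=\sum_{P:\ \tau(P)\ge b}(-1)^{n-\tau(P)}\ell_P.$$
Then $s_{2-n}=\ell(e_n)$ and $s_{n-1}=0$. By (9),
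$$0\le\ell(z(I_b))=\begin{cases}s_b&\text{if }b\not\equiv n,\\ \ell(e_n)-s_b&\text{if }b\equiv n.\end{cases}\tag{12}$$
Also $s_b\ge s_{b\pm1}$ when $b\equiv n$, because all $\ell_P\ge0$. Hence
$$0\le s_b\le\ell(e_n)\qquad\text{for all }b.\tag{13}$$

Now suppose that a linear form $\ell$ is nonnegative on $S$ and that $\ell(\delta)=0$. By (7), it vanishes on $e_n$ and on the frozen elements. By (13), all $s_b$ vanish, so $\ell=0$.

Thus $\delta$ is interior to the cone of $S$. Lemmas 5.1 and 5.2 therefore give a finite set $\mathcal F$ of integral forms with $\ell(\delta)=1$ that cuts out $S$. By (7), each $\ell\in\mathcal F$ has $\ell(e_n)=0$ or $\ell(e_n)=1$.

### 6.3. The forms with $\ell(e_n)=0$

Call $z=(T,\epsilon)$ *admissible* if, for each $k<n$ separately, there is a weight vector $f$ with $\operatorname{in}f=T$ and $d_k(f)\le\epsilon_k$. By Proposition 3.2(1), every lattice point satisfying (P0) and (P1) is admissible.

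**Lemma 6.2.** *Let $z$ be admissible.*

1. *$\ell(z)\ge0$ for every $\ell\in\mathcal F$ with $\ell(e_n)=0$.*
2. *If $\epsilon_n\ge\min(\alpha_n,\ \mu_1-\alpha_{n-1})$, then $z\in S$.*

*Proof.* (1) By (8), at most one $k$ has $\ell(e_k)\ne0$. Take the vector $f$ belonging to that $k$, or to any $k$ if there is none. Then
$$\ell(z)\ge\ell\big(T,(d_1(f),\dots,d_n(f))\big)\ge0.$$

(2) By (1), $z+Ne_n\in S$ for large $N$. Let $f\in V_\mu(\alpha)$ be a witness.

For any tableau $T'$, the number $d_n(\Delta_{T'})$ counts the columns containing $n$ but not $n-1$. So every element of $V_\mu(\alpha)$ has $d_n\le\min(\alpha_n,\mu_1-\alpha_{n-1})$. Hence $f$ is also a witness for $z$. ∎

### 6.4. The forms with $\ell(e_n)=1$

**Proposition 6.3.** *Every $\ell\in\mathcal F$ with $\ell(e_n)=1$ is the sum of $\pi$ along a chain.*

*Proof.* By (7), $\ell$ vanishes on the frozen elements, so §6.2 applies. By (13), the integers $s_b$ all lie in $\{0,1\}$. They start at $1$ and end at $0$. It follows that
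$$\ell=\pi(P_1)+\cdots+\pi(P_h),$$
where the times of the nodes increase strictly, the layers alternate in parity, and the first and last layers are $\equiv n$. It remains to check the endpoints and the sizes of the steps.

*The endpoints lie in layer $n$.* Suppose that $P_h$ has time $\tau$ and layer at most $n-2$. Then $\ell$ takes the value $-1$ on the element (10) with $b=\tau$ and $k=n-1$.

Suppose that $P_1$ has time $\tau$ and layer at most $n-2$. Then $\ell$ takes the value $-1$ on the element (11) with $b=\tau+1$ and $k=n-1$. Both cases are impossible, because these elements lie in $S$.

*Consecutive layers differ by one.* Let $P,P'$ be consecutive nodes, with layers $j,j'$ and times $\tau<\tau'$. Put $b=\tau$ and $b'=\tau'+1$, so that $b\equiv b'\equiv j$.

By (12), $\ell(z(I_{b'}))=0$. The array $U_b-U_{b'}$ equals $-1$ at $P$, equals $+1$ at $P'$, and vanishes at the other $P_s$. Suppose that $|j-j'|\ge3$. We construct $z\in S$ with $\ell(z)=-1$, which is a contradiction.

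**Case 1: $j'\ge j+3$.** Put $k=j'-2$ and $q=|I_{b'}\cap[k]|=(k-1+b')/2$. Define
$$I=I_b\cap[k],\qquad J=[q]\cup\big(I_{b'}\cap[k+1,n]\big),$$
$$z=z(I)+z(J)-\mathbf 1_{k-1\notin J}\,e_k.$$

We have $k-1\in I$, $k+1\in J\setminus I$ and $|I|=(k-1+b)/2<q$. So if $k-1\notin J$, Lemma 3.1 supplies the vector required for the index $k$. In all other cases the product $\Delta_I\Delta_J$ serves. Hence $z$ is admissible. Since $\epsilon_n=\mathbf 1_{n\in J}=\alpha_n$, Lemma 6.2 gives $z\in S$.

By (6),
$$\pi(z(J))=U_{b'}^{>k}+\mathbf 1_{b'\equiv n}\,\pi(e_n)+\mathbf 1_{k-1\notin J}\,\pi(e_k).$$
Together with (9) and (10), this gives
$$\pi(z)=\pi(z(I_{b'}))+(U_b-U_{b'})^{\le k}.$$
As $j\le k<j'$, we get $\ell(z)=-1$.

**Case 2: $j'\le j-3$.** Put $k=j-2$ and $q=|I_b\cap[k]|=(k+b)/2$, so that $0\le q\le k-2$. Define
$$I=[k-q+1,k]\cup\big(I_b\cap[k+1,n]\big),\qquad J=I_{b'}\cup[k+1,n],$$
$$z=z(I)+z(J)-\mathbf 1_{k-1\in I}\,e_k.$$

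We have $k-1\notin J$ and $k+1\in J\setminus I$. If $k-1\in I$, then
$$|I\cap[k-1]|=q-1<(k+b')/2-1=|J\cap[k-1]|,$$
so Lemma 3.1 applies. As before, $z$ is admissible. Since $\epsilon_n=\mathbf 1_{n-1\notin I}=\mu_1-\alpha_{n-1}$, Lemma 6.2 gives $z\in S$.

We claim that
$$\pi(z(I))=U_b^{>k}+\mathbf 1_{b\equiv n}\,\pi(e_n)-\mathbf 1_{k-1\notin I}\,\pi(e_k).$$
For $q\ge2$ this follows from (6): in the layers up to $k$, the interval $[k-q+1,k]$ contributes zero, just as a frozen interval does. For $q\le1$ we have $I=I_b$ and $U_b^{\le k}=-\pi(e_k)$, so it follows from (9).

Together with (9) and (11), this gives
$$\pi(z)=\pi(z(I_{b'}))+(U_b-U_{b'})^{>k}.$$
As $j'\le k<j$, we get $\ell(z)=-1$. ∎

By Lemma 6.2(1) and Proposition 6.3, every $\ell\in\mathcal F$ is nonnegative on $\mathcal P\cap M$. Therefore
$$\mathcal P\cap M\subset S_K\qquad\text{whenever }\operatorname{char}K>0.\tag{14}$$

## 7. Proofs of the main results

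**Proof of Theorem 2.2 and Theorem A.** Fix $(\mu,\alpha,\epsilon)$. In the standard monomial basis, $W_K(\mu,\alpha,\epsilon)$ is the kernel of an integer matrix that does not depend on $K$. So its dimension over $\mathbb C$ equals its dimension over $\overline{\mathbb F}_p$ for large $p$.

By (14), this dimension is at least the number of lattice points of $\mathcal P$ with the given $(\mu,\alpha,\epsilon)$. By Proposition 4.4, all leading exponents over $\mathbb C$ are among these points. Hence the two finite sets coincide, and $S_{\mathbb C}=\mathcal P\cap M$. Theorem A now follows from Lemma 2.1. ∎

**Proof of Theorem B.** Let $A$ be the algebra of conformal blocks on the three-pointed line. Let $A_\Gamma\subset\bigotimes_vA$ be the sum of those graded pieces in which all levels agree and the two weights on each internal edge are dual.

Manon's theorem [M2, Theorem 1.1] states that the Cox ring of the moduli stack degenerates flatly to $A_\Gamma$. His degeneration respects the grading by leaf weights and level.

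By Lemma 2.1, $A$ embeds in the polynomial ring $\mathbb C[x,q_1,\dots,q_n]$, with graded pieces $W_{\mathbb C}(\mu,\alpha,\epsilon)\,q^\epsilon$. Thus $A_\Gamma$ is a subalgebra of a tensor product of polynomial rings. Give that tensor product the product lexicographic order.

Each graded piece of $A_\Gamma$ is a tensor product of spaces $W_{\mathbb C}$. Its leading monomials are the products of the leading monomials of the factors. By Theorem 2.2, the initial algebra of $A_\Gamma$ is therefore $\mathbb C[S_\Gamma]$.

The semigroup $S_\Gamma$ consists of all lattice points of a rational polyhedral cone. So it is saturated, and it is finitely generated by Gordan's lemma. A subalgebra with finitely generated initial algebra degenerates to that initial algebra in a flat family over $\mathbb A^1$ [CHV]. Choosing multihomogeneous generators makes this family respect the grading. This proves (1).

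Flatness preserves the dimension of each graded piece, which gives (2). Restricting to the degrees $(N\vec\lambda,NL)$ with $N\ge0$ and taking $\operatorname{Proj}$ gives (3). ∎

**Proof of Corollary C.** Introduce a real variable $\phi(P)$ for each node $P$, and impose the conditions
$$0\le\phi(P)\le\pi(P)\quad\text{for }P\text{ in layer }n,$$
$$\phi(P')\le\phi(P)+\pi(P')\quad\text{for each allowed step }P\to P'.$$
Summing along a chain shows that these conditions imply (P2). Conversely, if (P2) holds, they are satisfied by taking $\phi(P)$ to be the least sum of $\pi$ along a sequence of allowed steps from layer $n$ to $P$.

So the polytope of Theorem A is the projection of a polyhedron with $O(n^2)$ variables and $O(n^3)$ inequalities. Linear programming decides in polynomial time whether it is empty.

The polytope is rational. By Theorem A, it is nonempty exactly when $N_{k\lambda,k\mu}^{k\nu}(kL)>0$ for some $k\ge1$. Belkale's saturation theorem [Bel] says that, when $\lambda+\mu-\nu$ lies in the root lattice, this is equivalent to $N_{\lambda\mu}^\nu(L)>0$. ∎

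The last step is the same use of saturation as in the known algorithm for classical Littlewood–Richardson coefficients [MNS].
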